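\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Quadrilinear Oscillatory Integrals beyond the H\"ormander Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a real analytic function of four variables. We estimate the integral of $e^{i\lambda\phi}$ against a product of four bounded functions, each of one variable. H\"ormander's theorem gives $O(\lambda^{-1})$. For three functions, Christ determined when the corresponding exponent $1/2$ can be exceeded. We solve this problem for four functions. Under two auxiliary conditions on $\phi$, we prove that a bound $O(\lambda^{-1-\delta})$ holds if and only if $\phi$ cannot be made stationary along a surface by subtracting functions of the separate variables. In particular, it holds for generic phases. The proof combines a phase space decomposition with a sum-product estimate for a holonomy group attached to $\phi$.
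\end{abstract}

\maketitle

\section{Introduction}

Let $U\subset\R^{n}$ be open and connected, let $\phi\colon U\to\R$ be real analytic and let $\chi\in C_{c}^{\infty}(U)$. For $\lambda\geq1$ consider the multilinear form
\[\Lambda(f_{1},\ldots,f_{n})=\int e^{i\lambda\phi(x)}\chi(x)\prod_{j=1}^{n}f_{j}(x_{j})\,dx.\]
A basic problem, stated by Christ as \cite[Question~1.1]{christ}, is to decide for which $\gamma$ we have
\begin{equation}\label{eq:question}
\Lambda(f_{1},\ldots,f_{n})\ll\lambda^{-\gamma}\prod_{j}\norm{f_{j}}_{\infty}.
\end{equation}
No smoothness is assumed of the $f_{j}$, and they may depend on $\lambda$. For $n=2$ and non-vanishing mixed derivative the best exponent is $1/2$, by H\"ormander \cite{hormander}. Larger $n$ were studied by Phong, Stein and Sturm \cite{pss}, Carbery and Wright \cite{cw}, and Gilula, Gressman and Xiao \cite{ggx}. Christ, Li, Tao and Thiele \cite{cltt} treated more singular forms, and Gressman and Urheim \cite{gu} proved stable estimates for an even number of functions on a hypersurface.

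For $n=3$ the exponent $1/2$ follows by freezing a variable. Christ \cite[Theorem~4.1]{christ} was the first to go beyond it for generic phases. Assuming that the mixed second derivatives of $\phi$ do not vanish, he proved that \eqref{eq:question} holds with some $\gamma>1/2$ unless $\phi-\sum h_{j}(x_{j})$ is stationary along a surface for suitable $h_{j}$. In the excluded case $1/2$ is optimal.

For the rest of the paper $n=4$, and subscripts on $\phi$ denote partial derivatives. Our first assumption is the following.
\begin{enumerate}[(A)]
\item Whenever $\{i,j,k,l\}=\{1,2,3,4\}$, the determinant $\phi_{ik}\phi_{jl}-\phi_{il}\phi_{jk}$ vanishes nowhere on $U$.
\end{enumerate}
H\"ormander's theorem, applied to $f_{1}\otimes f_{2}$ and $f_{3}\otimes f_{4}$, then gives
\begin{equation}\label{eq:hormander}
\Lambda(f_{1},\ldots,f_{4})\ll\lambda^{-1}\prod_{j}\norm{f_{j}}_{2}.
\end{equation}
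Some special phases allow more: for $x_{1}x_{2}+x_{2}x_{3}+x_{3}x_{4}$ one can take $\gamma=3/2$, which is the largest possible value \cite[\S2]{christ}. To our knowledge, no exponent above $1$ was known for generic phases.

We call $\phi$ \emph{degenerate} if there are a two dimensional analytic submanifold $S\subset U$ and analytic functions $h_{j}$ of one variable such that the gradient of $\phi-\sum h_{j}(x_{j})$ vanishes on $S$. For $\{i,j,k,l\}=\{1,2,3,4\}$ put
\[\vartheta_{l}=\phi_{ij}\phi_{ik}\,dx_{i}+\phi_{ij}\phi_{jk}\,dx_{j}+\phi_{ik}\phi_{jk}\,dx_{k}.\]
Our second assumption only excludes the solutions of four differential equations.
\begin{enumerate}[(A)]\setcounter{enumi}{1}
\item None of the four forms $\vartheta_{l}\wedge d\vartheta_{l}\wedge dx_{l}$ vanishes identically on $U$.
\end{enumerate}
Our main result is the analogue of Christ's theorem for four functions.

\begin{thm}\label{thm:main}
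Let $\phi$ be real analytic on a connected open set $U\subset\R^{4}$ and satisfy \textup{(A)} and \textup{(B)}. Then the following are equivalent.
\begin{enumerate}[(i)]
\item The phase $\phi$ is not degenerate.
\item For every $\chi\in C_{c}^{\infty}(U)$ there is a $\delta>0$ such that, for all $\lambda\geq1$ and all bounded $f_{j}$,
\begin{equation}\label{eq:main}
\Lambda(f_{1},\ldots,f_{4})\ll\lambda^{-1-\delta}\prod_{j}\norm{f_{j}}_{\infty}.
\end{equation}
\end{enumerate}
\end{thm}

The hypotheses hold generically, in the following sense.

\begin{thm}\label{thm:generic}
Let $\phi$ be any real analytic function near $x^{0}\in\R^{4}$. For almost every polynomial $P$ of degree at most six, the phase $\phi+P$ has property \textup{(ii)} on a neighbourhood of $x^{0}$.
\end{thm}

We also record two consequences. The second depends on the fact that $\lambda^{-1-\delta}$, unlike $\lambda^{-1}$, is integrable at infinity.

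\begin{thm}\label{thm:apps}
Suppose that \eqref{eq:main} holds for $\phi$ and $\chi$.
\begin{enumerate}[(i)]
\item If $1\leq\lambda\leq N$ and $\abs{c_{j}(n)}\leq1$, then
\[\sum_{\mathbf{n}\in\mathbb{Z}^{4}}\chi(\mathbf{n}/N)\,e^{i\lambda\phi(\mathbf{n}/N)}\prod_{j}c_{j}(n_{j})\ll N^{4}\lambda^{-1-\delta}.\]
\item If $A_{1},\ldots,A_{4}\subset\R$ are compact, $\chi>0$ on their product, and their Hausdorff dimensions add up to more than $4-\delta$, then $\phi(A_{1}\times\cdots\times A_{4})$ contains an interval.
\end{enumerate}
\end{thm}

\begin{remark}
As in \cite{christ}, we work in phase space and split a function into a concentrated and a diffuse part. With three functions the diffuse part can be estimated by taking absolute values of wave packet coefficients. With four functions this only recovers $\lambda^{-1}$. We show instead that, if \eqref{eq:hormander} is nearly attained, then certain local autocorrelations of $f_{1}$ are nearly invariant under a group of $2\times2$ matrices. This is ruled out by a theorem of He and de Saxc\'e \cite{hds}, which extends Bourgain's estimate for multiplicative convolutions \cite{bourgain}. The comparison of nearby points in Section~\ref{sec:sharp} is related to the proximity method for Elekes--Szab\'o problems, see \cite{sz}.
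\end{remark}

\begin{remark}
Interpolation with \eqref{eq:hormander} gives an exponent above $1$ for $f_{j}\in L^{p}$, for every $p>2$. Our $\delta$ is not explicit, and we do not determine the optimal exponent. Condition (B) enters only in Lemma~\ref{lem:irred}. We do not know whether it can be removed.
\end{remark}

\section{The Geometry of the Phase}

In Sections 2--4, until the final proof, $\phi$ satisfies (A) and (B) and is not degenerate. Implied constants may depend on $\phi$ and $\chi$. Define
\[z_{j}(x)=(x_{j},\phi_{j}(x))\in\R^{2}.\]
Condition (A) says that $(z_{i},z_{j})$ is a local diffeomorphism for all $i\neq j$. Fix $x^{0}\in U$ and a closed cube $B\subset U$ centred at $x^{0}$, near which these six maps are injective. Choose closed discs $D_{1}$ and $D_{2}$, centred at $z^{0}=z_{1}(x^{0})$ and $w^{0}=z_{2}(x^{0})$, such that $D_{1}\times D_{2}$ is the image under $(z_{1},z_{2})$ of a compact set $\Omega$ in the interior of $B$. We identify $\Omega$ with $D_{1}\times D_{2}$ and write $x=(z,w)$. By a partition of unity it is enough to prove \eqref{eq:main} for $\chi$ supported in the interior of $\Omega$.

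\subsection{The Holonomy Group}
By (A), in the coordinates $(z,w)$ we have
\[\ker dz_{4}=\{(v,Mv):v\in\R^{2}\},\qquad\ker dz_{3}=\{(v,M'v):v\in\R^{2}\},\]
where $M=M(z,w)$ and $M'$ are invertible matrices depending analytically on the point. Evaluating the identity $\sum dx_{j}\wedge d\phi_{j}=0$ on one vector from each kernel gives $v\wedge v'+Mv\wedge M'v'=0$ for all $v,v'$. Hence
\begin{equation}\label{eq:prop}
M'=-M/\det M.
\end{equation}
Put $\alpha(z)=M(z,w^{0})^{-1}M(z^{0},w^{0})$ and $\beta(w)=M(z^{0},w)$, and define $N$ by
\[M(z,w)=\beta(w)N(z,w)\alpha(z)^{-1}.\]
Then $N(z^{0},w)=N(z,w^{0})=I$. Let $\cH\subset\mathrm{GL}_{2}(\R)$ be the group generated by all the $N(z,w)$. It is path connected.

\begin{lemma}\label{lem:irred}
The group $\cH$ preserves no line in $\R^{2}$.
\end{lemma}
\begin{proof}
Suppose that it preserves $\ell$. The line fields $\ell_{1}(z)=\alpha(z)\ell$ and $\ell_{2}(w)=\beta(w)\ell$ satisfy $M\ell_{1}=\ell_{2}$. Products of their integral curves foliate the interior of $\Omega$ by analytic surfaces with tangent planes $\Pi=\ell_{1}\oplus\ell_{2}$. By \eqref{eq:prop}, $\Pi$ meets both $\ker dz_{3}$ and $\ker dz_{4}$ non-trivially. Thus every $dz_{j}$ has rank at most one on $\Pi$, that is,
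\begin{equation}\label{eq:null}
dx_{j}\wedge d\phi_{j}=0\quad\text{on $\Pi$,}\qquad j=1,\ldots,4.
\end{equation}
If at some point none of the $dx_{j}$ vanishes on $\Pi$, then on the leaf through that point each $\phi_{j}$ is locally an analytic function of $x_{j}$. This would make $\phi$ degenerate.

By analyticity, some $dx_{l}$ therefore vanishes on $\Pi$ everywhere. Since \eqref{eq:null} is symmetric in the indices, we may take $l=4$. By (B), $\phi_{12}\phi_{13}\phi_{23}$ is non-zero on a dense open set. If $\Pi$ has normal $(n_{1},n_{2},n_{3})$ inside $\ker dx_{4}$, then \eqref{eq:null} reads $\phi_{23}n_{1}=\phi_{13}n_{2}=\phi_{12}n_{3}$. Hence $\Pi=\ker\vartheta_{4}\cap\ker dx_{4}$ on that open set. As $\Pi$ is integrable, $\vartheta_{4}\wedge d\vartheta_{4}\wedge dx_{4}$ vanishes there, and so on all of $U$. This contradicts (B).
\end{proof}

Let $E$ be the linear span of $\cH$. It is an algebra acting irreducibly on $\R^{2}$, so $E=\mathrm{M}_{2}(\R)$ or $E\cong\mathbb{C}$. Fix a Euclidean norm on the polynomials of degree at most two on $E$. Let $\cP$ consist of those of norm one which are affine, or are multiples of $g\mapsto\det(g-y)$ for some $y\in E$. The quadratic part of $\det(g-y)$ does not depend on $y$, while its linear part tends to infinity with $y$. It follows that $\cP$ is compact. We set
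\begin{equation}\label{eq:g}
g(z';z,w,w')=N(z',w')^{-1}N(z,w')N(z,w)^{-1}N(z',w).
\end{equation}

\begin{lemma}\label{lem:poly}
There is an $l\geq1$ such that, for all $P\in\cP$ and $z'\in D_{1}$, the analytic function
\[F_{P,z'}(t_{1},\ldots,t_{l})=P\bigl(g(z';t_{1})\cdots g(z';t_{l})\bigr),\qquad t_{i}\in D_{1}\times D_{2}\times D_{2},\]
does not vanish identically.
\end{lemma}
\begin{proof}
We first check that no $P\in\cP$ vanishes on $\cH$. If an affine function does, then its linear part vanishes on all $g(h-I)$ with $g,h\in\cH$. These elements span a non-zero two-sided ideal of the simple algebra $E$, so the function is zero.

Next consider $\det(g-y)$. If $E\cong\mathbb{C}$, it vanishes only at $g=y$. Suppose that $E=\mathrm{M}_{2}(\R)$. Being path connected, $\cH$ is a connected Lie subgroup. If it were solvable, it would preserve a non-real complex line and its conjugate, and so be abelian. Hence it is not solvable, and it contains $\mathrm{SL}_{2}(\R)$. On $\mathrm{SL}_{2}(\R)$ the function $\det(g-y)$ agrees with a non-zero affine function, and the first argument applies to this group.

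The spaces of polynomials of degree at most two that vanish on all products of $k$ matrices $N(z,w)^{\pm1}$ decrease with $k$. They therefore stabilise, and for some $k$ the space contains no element of $\cP$. Finally, the set of values of $g(z';\cdot)$ is closed under inversion, and
\[N(z,w)=g(z';z^{0},w,w^{0})\,g(z';z,w,w^{0})^{-1}.\]
So we can take $l=2k$.
\end{proof}

\subsection{Concentration near Curves}
We use the word \emph{definable} for the o-minimal structure $\R_{\mathrm{an}}$ of globally subanalytic sets. The restriction of $\phi$ to $B$ is definable. We refer to \cite{vddm} for cell decomposition with analytic cells, definable choice, and the existence of one-sided limits of bounded definable functions. We also use that $\R_{\mathrm{an}}$ is polynomially bounded: a positive definable function $\theta$ on $(0,1)$ satisfies $\theta(t)>t^{A}$ for some $A$ and all small $t$.

By a \emph{family of curves} we mean a definable family of subsets of a bounded region of $\R^{2}$, each of dimension at most one. We write $C^{(\rho)}$ for the closed $\rho$-neighbourhood of $C$. Every member of such a family is a union of $O(1)$ points and monotone arcs, so $C^{(\rho)}$ has area $O(\rho)$ for $\rho\leq1$. The boundaries of a uniformly bounded definable family of planar sets form a family of curves.

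A \emph{weight} is a Borel function $m\geq0$ on $\R^{2}$ with $\int m(y,\xi)\,d\xi\leq1$ for all $y$. Given weights $m_{1},\ldots,m_{4}$, we abbreviate $m_{j}(z_{j}(x))$ to $m_{j}$ and define a measure on $\Omega$ by
\[d\omega=(m_{1}m_{2}m_{3}m_{4})^{1/2}\,dx.\]
Let $\pi_{ij}(x)=(x_{i},x_{j})$. Any two of the $z_{j}$ can serve as coordinates, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:proj}
\omega(Y)^{2}\ll\int_{Y}m_{i}m_{j}\,dx\ll\abs{\pi_{ij}Y},\qquad Y\subset\Omega,\quad i\neq j.
\end{equation}
In the next two lemmas the constants depend on the family, but not on the weights.

\begin{lemma}\label{lem:four}
For every family of curves there is a $c>0$ such that, for any members $C_{1},\ldots,C_{4}$ and any $\rho>0$,
\[\omega\{x:z_{j}(x)\in C_{j}^{(\rho)}\text{ for all }j\}\ll\rho^{c}.\]
\end{lemma}
\begin{proof}
Let $\rho\leq t<1$. By cell decomposition, each $C_{j}$ is the union of $O(1)$ subsets of vertical lines and $O(1)$ graphs of $C^{1}$ functions $h$ on intervals, where either $\abs{h'}\leq1/t$ throughout or $\abs{h'}>1/t$ throughout. The pieces depend definably on $C_{j}$ and $t$. The $\rho$-neighbourhoods of the vertical and the steep pieces project to sets of length $O(t)$, so by \eqref{eq:proj} they contribute $O(t^{1/2})$.

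Extend the remaining functions by constants to $1/t$-Lipschitz functions on $\R$. We have to bound the measure of $O(1)$ sets
\[Z=\{x\in\Omega:\abs{\phi_{j}(x)-h_{j}(x_{j})}\leq\tau\text{ for all }j\},\]
with $\tau=2\rho/t$. Let $\theta(t)$ be the infimum of the $\tau\in(0,1]$ for which some such $\pi_{12}Z$ contains an open disc of radius $t$, with $\theta(t)=1$ if there is none. This function is definable.

We claim that $\theta(t)>0$. Otherwise we can choose the $h_{j}$ and the disc definably in $\tau$, and let $\tau\to0$. The $h_{j}$ converge locally uniformly to definable functions $h_{j}^{0}$. Since $\Omega$ is compact, the projection of the definable set
\[\{x\in\Omega:\phi_{j}(x)=h_{j}^{0}(x_{j})\text{ for all }j\}\]
contains a disc. This set therefore contains an analytic surface $S$. After shrinking $S$, each $x_{j}$ is either constant on $S$ or takes values in an interval where $h_{j}^{0}$ is analytic. Thus $\phi$ is degenerate, which proves the claim.

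It follows that $\theta(t)>t^{A}$ for small $t$. Take $t=(2\rho)^{1/(A+1)}$, with $\rho$ small. Then $\pi_{12}Z$ contains no disc of radius $t$, so it lies within distance $t$ of its boundary and has area $O(t)$. By \eqref{eq:proj}, $\omega(Z)\ll t^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:one}
For every family of curves there is a $c>0$ such that, for any member $C$, any $i$ and any $\rho>0$,
\[\omega\{x:z_{i}(x)\in C^{(\rho)}\}\ll\rho^{c}.\]
\end{lemma}
\begin{proof}
We may assume that $\rho$ is small. Let $Y\subset\Omega$ be a Borel set with $z_{i}(Y)\subset C^{(\rho)}$ and $\omega(Y)=\epsilon>0$. Write $\{i,j,k,l\}=\{1,2,3,4\}$, and let $g$ be the density of the image of $\omega|_{Y}$ under $z_{j}$. Let $Y'$ be the part of $Y$ on which
\[(m_{1}m_{2}m_{3}m_{4})^{1/2}\leq Km_{j}m_{k}\quad\text{and}\quad g(z_{j}(x))\geq m_{j}/K.\]
Where the first inequality fails, the density of $\omega$ is at most $m_{i}m_{l}/K$. The set where the second fails has measure at most $K^{-1}\int_{z_{j}(\Omega)}m_{j}$. Hence $\omega(Y\setminus Y')\ll1/K$, and $\omega(Y')\geq\epsilon/2$ for a suitable $K\asymp1/\epsilon$.

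It follows that $\int_{Y'}m_{j}m_{k}\,dx\gg\epsilon^{2}$. So there is a point $z^{*}$ for which the section $X=z_{j}(Y'\cap\{z_{k}=z^{*}\})$ satisfies $\int_{X}m_{j}\gg\epsilon^{2}$. Therefore
\[\omega(Y\cap\{z_{j}\in X\})=\int_{X}g\geq\frac{1}{K}\int_{X}m_{j}\gg\epsilon^{3}.\]
On the other hand, $(z_{i},z_{k})$ are coordinates on $B$, so $X$ lies within $O(\rho)$ of
\[C_{j}=\{z_{j}(x):x\in B,\ z_{i}(x)\in C,\ z_{k}(x)=z^{*}\}.\]
As $C$ and $z^{*}$ vary, these sets form a family of curves.

Start with $Y=\{z_{i}\in C^{(\rho)}\}$ and apply this step for the three indices $j\neq i$ in turn. We obtain a set of measure $\gg\omega(Y)^{27}$ on which all four $z_{j}$ lie within $O(\rho)$ of curves from a fixed family. Lemma~\ref{lem:four} completes the proof.
\end{proof}

\section{An Averaging Inequality}

For a function $p$ on $\R^{2}$ we normalise the Fourier transform by $p(v)=\int\hat{p}(\eta)e^{i\eta\cdot v}\,d\eta$. The aim of this section is the following proposition, from which all the saving in Theorem~\ref{thm:main} comes.

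\begin{prop}\label{prop:key}
There is a $c>0$ with the following property. Let $T\geq1$, and let $p_{z}$ $(z\in D_{1})$ and $q_{w}$ $(w\in D_{2})$ be measurable families of non-negative continuous functions on $\R^{2}$ such that
\begin{equation}\label{eq:hyp}
\norm{q_{w}}_{2}\ll1,\qquad\norm{p_{z}}_{1}\norm{\hat{p}_{z}}_{1}\ll1,\qquad\iint_{\abs{v}\abs{\eta}\leq T}p_{z}(v)\abs{\hat{p}_{z}(\eta)}\,dv\,d\eta\ll\frac{1}{T}.
\end{equation}
Put $J(z,w)=\int p_{z}(v)\,q_{w}(M(z,w)v)\,dv$. Then, uniformly in the weights,
\[\int_{\Omega}J^{1/4}\,d\omega\ll T^{-c}.\]
\end{prop}

We need the theorem of He and de Saxc\'e on Fourier decay in simple algebras. We state it for our algebra $E$ and for measures of bounded support, with the constants renamed. Here $\nu^{*s}$ is the law of a product of $s$ independent matrices with law $\nu$.

\begin{thm}[Theorem~2.1 in \cite{hds}]\label{thm:hds}
Given $\kappa>0$ and a compact subset of $E$, there are $s\in\mathbb{N}$ and $\epsilon>0$ such that the following holds for all sufficiently large $X$. Let $\nu$ be a probability measure on that subset. Suppose that for every $\rho\geq1/X$, every proper affine subspace $W\subset E$ and every $y\in E$,
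\[\nu(W^{(\rho)})\leq X^{\epsilon}\rho^{\kappa},\qquad\nu\{g:\abs{\det(g-y)}\leq\rho\}\leq X^{\epsilon}\rho^{\kappa}.\]
Then $\abs{\int e^{i\xi(g)}\,d\nu^{*s}(g)}\leq X^{-\epsilon}$ for every real linear form $\xi$ on $E$ of norm $X$.
\end{thm}

Given probability measures $\mu_{j}$ on $D_{j}$ and a point $z'\in D_{1}$, let $\nu_{z'}$ be the law of the matrix \eqref{eq:g} when $(z,w,w')$ has law $\mu_{1}\otimes\mu_{2}\otimes\mu_{2}$. The next lemma reduces the hypotheses of Theorem~\ref{thm:hds} to a statement about curves.

\begin{lemma}\label{lem:nonconc}
Let $l$ be as in Lemma~\ref{lem:poly}. There are a family of curves $\cC$ and an $A>0$ such that, for all $\mu_{1}$, $\mu_{2}$, $z'$, all $P\in\cP$ and all small $t$,
\[\nu_{z'}^{*l}\{\abs{P}\leq t^{A}\}\leq3l\max_{j=1,2}\,\sup_{C\in\cC}\mu_{j}(C^{(t)}).\]
\end{lemma}
\begin{proof}
The function $F_{P,z'}$ is defined on a product of $n=3l$ discs. Let $S_{n}=\{\abs{F_{P,z'}}\leq\rho\}$. Inductively, let $S_{i-1}$ be the set of points in the product of the first $i-1$ discs over which the fibre of $S_{i}$ contains an open disc of radius $t$. Thus $S_{0}$ is a point or is empty. All these sets depend definably on $(P,z',\rho,t)$. Let $\cC$ consist of the boundaries of all the fibres.

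If $S_{0}$ is not empty, then $S_{n}$ has Lebesgue measure at least $(\pi t^{2})^{n}$. For fixed $t$ this cannot happen with arbitrarily small $\rho$. Indeed, by compactness some $F_{P,z'}$ would then vanish on a set of positive measure, contrary to Lemma~\ref{lem:poly}. By polynomial boundedness, there is an $A$ such that $S_{0}$ is empty for $\rho=t^{A}$, all small $t$ and all $(P,z')$.

In that case, for every point of $S_{n}$ there is an $i$ such that its first $i$ coordinates lie in $S_{i}$, but its first $i-1$ coordinates do not lie in $S_{i-1}$. Its $i$th coordinate is then within $t$ of a member of $\cC$ that is determined by the earlier coordinates. The result follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may assume that $T$ is large. Since $\norm{p_{z}}_{2}^{2}\leq\norm{p_{z}}_{1}\norm{\hat{p}_{z}}_{1}$, after dividing by constants we may also assume that $\norm{p_{z}}_{2},\norm{q_{w}}_{2}\leq1$. In particular $J\ll1$.

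Let $K$ be a small power of $T$, to be chosen below. For $j=1,2$, let $\omega_{j}$ be the density of the image of $\omega$ under $z_{j}$, and put $G_{j}=\{z\in D_{j}:\omega_{j}(z)\geq m_{j}(z)/K\}$. Then $\omega\{z_{j}\notin G_{j}\}\ll1/K$, and two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:reduce}
\int_{\Omega}J^{1/4}\,d\omega\ll\frac{1}{K}+\biggl(\int_{G_{1}}\int_{G_{2}}J(z,w)\,m_{1}(z)m_{2}(w)\,dw\,dz\biggr)^{1/4}.
\end{equation}
If $\int_{G_{j}}m_{j}\leq1/K$ for some $j$, we are done. Otherwise let $\mu_{j}$ be the probability measure proportional to $m_{j}\one_{G_{j}}$. Its density is at most $K^{2}\omega_{j}$. By Lemmas~\ref{lem:one} and~\ref{lem:nonconc} there is a $\kappa>0$, independent of $K$ and the weights, such that
\[\nu_{z'}^{*l}\{\abs{P}\leq\rho\}\ll K^{2}\rho^{\kappa},\qquad P\in\cP,\quad\rho>0.\]
Let $s$ and $\epsilon$ be given by Theorem~\ref{thm:hds}, and take $K=T^{\epsilon/3}$. Then the theorem applies to $\nu_{z'}^{*l}$ for every $X\gg T$. By Lemma~\ref{lem:irred}, the linear form $g\mapsto\eta\cdot gv$ has norm $\asymp\abs{v}\abs{\eta}$ on $E$. With $k=ls$ we conclude that
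\begin{equation}\label{eq:decay}
\int e^{i\eta\cdot gv}\,d\nu_{z'}^{*k}(g)\ll T^{-\epsilon}\qquad\text{if }\abs{v}\abs{\eta}\gg T.
\end{equation}

Let $\pi(g)p=\abs{\det g}^{-1/2}p\circ g^{-1}$ be the usual unitary representation on $L^{2}(\R^{2})$. Put $\tilde{p}_{z}=\pi(\alpha(z))^{-1}p_{z}$ and $\tilde{q}_{w}=\pi(\beta(w))^{-1}q_{w}$. These functions satisfy \eqref{eq:hyp} with a constant multiple of $T$ in place of $T$. Write $\E$ for averages over independent variables with laws $\mu_{1}$ and $\mu_{2}$. The double integral in \eqref{eq:reduce} is $O(\Xi)$, where
\[\Xi=\E_{z,w}\langle\pi(N(z,w))\tilde{p}_{z},\tilde{q}_{w}\rangle.\]
The Cauchy--Schwarz inequality removes $\tilde{q}_{w}$:
\[\Xi^{2}\leq\E_{w}\norm[\big]{\E_{z}\pi(N(z,w))\tilde{p}_{z}}^{2}=\E_{z,z'}\bigl\langle\tilde{p}_{z},\E_{w}\pi(N(z,w)^{-1}N(z',w))\tilde{p}_{z'}\bigr\rangle.\]
A second application removes $\tilde{p}_{z}$:
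\[\Xi^{4}\leq\E_{z,z'}\norm[\big]{\E_{w}\pi(N(z,w)^{-1}N(z',w))\tilde{p}_{z'}}^{2}=\E_{z'}\langle L_{z'}\tilde{p}_{z'},\tilde{p}_{z'}\rangle.\]
Here $L_{z'}=\int\pi(g)\,d\nu_{z'}(g)$, and by construction this operator is positive semidefinite. Write $p=\tilde{p}_{z'}$. The spectral theorem, the non-negativity of $p$ and Fourier inversion give
\[\langle L_{z'}p,p\rangle^{k}\leq\langle L_{z'}^{k}p,p\rangle\ll\iint p(v)p(gv)\,dv\,d\nu_{z'}^{*k}(g)=\iint p(v)\hat{p}(\eta)\int e^{i\eta\cdot gv}\,d\nu_{z'}^{*k}(g)\,dv\,d\eta.\]
By \eqref{eq:hyp} and \eqref{eq:decay} this is $O(T^{-1}+T^{-\epsilon})$. Substituting into \eqref{eq:reduce} proves the proposition.
\end{proof}

\section{Phase Space Analysis}

Let $\lambda$ be large and $\norm{f_{j}}_{\infty}\leq1$. We may assume that the $f_{j}$ are supported in a fixed interval. For $z=(y_{0},\xi)$ set
\[\varphi_{z}(y)=(\lambda/\pi)^{1/4}e^{-\lambda(y-y_{0})^{2}/2-i\lambda\xi y},\qquad\cG f(z)=(\lambda/2\pi)^{1/2}\langle f,\varphi_{z}\rangle.\]
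The map $\cG\colon L^{2}(\R)\to L^{2}(\R^{2})$ is an isometry, so $f_{j}=\cG^{*}F_{j}$ with $F_{j}=\cG f_{j}$. By Plancherel's theorem in $\xi$, each $\abs{F_{j}}^{2}$ is a weight. This is the only place where we use the boundedness of the $f_{j}$.

Choose powers of two
\[R\asymp\lambda^{-1/5},\qquad r\asymp\lambda^{-7/20},\qquad\sigma\asymp\lambda^{-2/5},\qquad\sigma_{0}\asymp\lambda^{-1/2},\]
and put $T=\lambda^{1/80}$. A \emph{$t$-square} is a dyadic square of side $t$. Call a $\sigma_{0}$-square $Q'$ \emph{heavy} if
\[\norm{F_{1}\one_{Q'}}_{2}>T^{-1}\norm{F_{1}\one_{Q}}_{2},\]
where $Q$ is the $r$-square containing it. Write $F_{1}=F^{\sharp}+F^{\flat}$, where $F^{\sharp}$ is the restriction of $F_{1}$ to the heavy squares. Every $r$-square $Q$ contains at most $T^{2}$ heavy squares. Since $\abs{F_{1}}^{2}$ is a weight, it follows that
\begin{equation}\label{eq:sharpmass}
\norm{F^{\sharp}\one_{Q}}_{2}^{2}\leq T^{2}\sigma_{0}.
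\end{equation}

Let $t\in\{r,\sigma\}$. We call a quadruple $(Q_{1},\ldots,Q_{4})$ of $t$-squares \emph{incident} if there is an $x$ in the support of $\chi$ with $\dist(z_{j}(x),Q_{j})\leq t$ for all $j$. The integral $\Lambda(\varphi_{\zeta_{1}},\ldots,\varphi_{\zeta_{4}})$ has a complex phase with non-negative imaginary part, whose gradient at $x$ has squared length $\sum\abs{z_{j}(x)-\zeta_{j}}^{2}$. Moreover $\lambda t^{2}\gg\lambda^{1/5}$. If $\zeta$ lies in a quadruple that is not incident, integration by parts therefore bounds the integral by $O_{A}(\lambda^{-A}(1+\abs{\zeta})^{-A})$ for every $A$. Hence, for $F_{1}'\in\{F^{\sharp},F^{\flat}\}$ and $F_{j}'=F_{j}$ $(j\geq2)$,
\begin{equation}\label{eq:local}
\Lambda(\cG^{*}F_{1}',f_{2},f_{3},f_{4})=\sum_{\text{incident}}\Lambda(g_{1},\ldots,g_{4})+O(\lambda^{-10}),\qquad g_{j}=\cG^{*}(F_{j}'\one_{Q_{j}}).
\end{equation}
We use $t=r$ for the diffuse part $F^{\flat}$ and $t=\sigma$ for the concentrated part $F^{\sharp}$.

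\subsection{The Diffuse Part}
For $v=(a,b)$ let $W(v)g(y)=e^{-i\sqrt{\lambda}\,by}g(y-a/\sqrt{\lambda})$, and let
\[p[g](v)=\abs{\langle W(v)g,g\rangle}^{2}\]
be the squared ambiguity function of $g$. We recall a consequence of Moyal's identity (see \cite[Chapter~1]{folland}). Up to a positive constant and a rotation through a right angle, the Fourier transform of $v\mapsto\abs{\langle W(v)g',g\rangle}^{2}$ is $\langle W(v)g,g\rangle\overline{\langle W(v)g',g'\rangle}$. With $g'=g$ this shows that $\widehat{p[g]}$ is a constant multiple of a rotation of $p[g]$, and that $\norm{p[g]}_{1}=2\pi\norm{g}_{2}^{4}$. With $g'=\varphi_{0}$, Plancherel's theorem gives
\[\int p[g](v)e^{-\abs{v}^{2}/2}\,dv\asymp\int\abs{\langle W(v)\varphi_{0},g\rangle}^{4}\,dv\ll\norm{g}_{2}^{2}\sup_{\zeta}\abs{\langle g,\varphi_{\zeta}\rangle}^{2}.\]
Both factors on the left have non-negative Fourier transforms, so translating the Gaussian cannot increase the integral. Therefore
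\begin{equation}\label{eq:ball}
\int_{\abs{v}\leq\sqrt{T}}p[g](v)\,dv\ll T\norm{g}_{2}^{2}\sup_{\zeta}\abs{\langle g,\varphi_{\zeta}\rangle}^{2}.
\end{equation}

The next lemma sharpens \eqref{eq:hormander} for quadratic phases. In the language of quantum optics, its proof computes the purity of one output of a beam splitter.

\begin{lemma}\label{lem:quad}
Let $\psi$ be the second order Taylor polynomial of $\phi$ at $x\in\Omega$. For Schwartz functions $g_{j}$,
\[\lambda\abs[\bigg]{\int e^{i\lambda\psi(y)}\prod_{j}g_{j}(y_{j})\,dy}\ll\norm{g_{3}}_{2}\norm{g_{4}}_{2}\biggl(\int p[g_{1}](v)\,p[g_{2}](M(x)v)\,dv\biggr)^{1/4}\ll\prod_{j}\norm{g_{j}}_{2}.\]
\end{lemma}
\begin{proof}
The second inequality follows from $p[g_{2}]\leq\norm{g_{2}}_{2}^{4}$. For the first, we rescale so that $\lambda=1$, which does not change the Hessian of $\psi$. Denote the integral by $\Lambda_{0}(g_{1},\ldots,g_{4})$. By (A) the operator
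\[Vg(y_{3},y_{4})=\iint e^{i\psi(y)}g(y_{1},y_{2})\,dy_{1}\,dy_{2}\]
is a unitary operator multiplied by a constant $\asymp1$. Let $\mathcal{K}$ be the integral operator with kernel $k=V(g_{1}\otimes g_{2})$. Then $\abs{\Lambda_{0}}\leq\norm{\mathcal{K}}\norm{g_{3}}_{2}\norm{g_{4}}_{2}$. Write $\overline{W}(a,b)=W(a,-b)$. Plancherel's theorem, applied to the kernel of $\mathcal{K}\mathcal{K}^{*}$ along lines parallel to the diagonal, gives
\begin{equation}\label{eq:purity}
\norm{\mathcal{K}}^{4}\leq\norm{\mathcal{K}\mathcal{K}^{*}}_{\mathrm{HS}}^{2}=\frac{1}{2\pi}\int\abs{\langle(\overline{W}(v_{3})\otimes1)k,k\rangle}^{2}\,dv_{3}.
\end{equation}

For $\tau\in\R^{4}$ put $v_{j}=dz_{j}(x)\tau$. The substitution $y\mapsto y+\tau$ shows that
\[\Lambda_{0}(W(v_{1})g_{1},\ldots,W(v_{4})g_{4})=\varepsilon\,\Lambda_{0}(g_{1},\ldots,g_{4}),\]
where $\abs{\varepsilon}=1$ and $\varepsilon$ does not depend on the $g_{j}$. Take $\tau\in\ker dz_{4}$, so that $v_{4}=0$ and $v_{2}=Mv_{1}$. As $g_{3}$ and $g_{4}$ are arbitrary, we get
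\[V(W(v_{1})g_{1}\otimes W(v_{2})g_{2})=\varepsilon\,(\overline{W}(v_{3})\otimes1)k.\]
Hence the integrand in \eqref{eq:purity} is $\asymp p[g_{1}](v_{1})\,p[g_{2}](Mv_{1})$. Finally, $v_{3}\mapsto v_{1}$ is a linear isomorphism with Jacobian $\asymp1$, again by (A).
\end{proof}

\begin{prop}\label{prop:flat}
For some $c>0$ we have $\Lambda(\cG^{*}F^{\flat},f_{2},f_{3},f_{4})\ll\lambda^{-1-c}$.
\end{prop}
\begin{proof}
Consider an incident quadruple of $r$-squares in \eqref{eq:local}, and put $n_{j}=\norm{F_{j}\one_{Q_{j}}}_{2}\geq\norm{g_{j}}_{2}$. The points $x\in\Omega$ with $\dist(z_{j}(x),Q_{j})\leq2r$ for all $j$ form a set of measure $\gg r^{4}$. Fix one of them, and let $\psi$ be as in Lemma~\ref{lem:quad}.

Outside an interval of length $O(r)$ about $x_{j}$, the function $g_{j}$ has $L^{1}$ norm $O_{A}(\lambda^{-A})$. On the product of these intervals we can write
\[\chi(y)e^{i\lambda\phi(y)}=e^{i\lambda\psi(y)}\bigl(\chi(x)+b((y-x)/r)\bigr),\]
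where $b$ has support in a fixed compact set and all its derivatives are $O(\lambda r^{3}+r)=O(\lambda^{-1/20})$. We express $b$ by its Fourier transform, which only modulates the $g_{j}$, and apply Lemma~\ref{lem:quad}. This yields
\begin{equation}\label{eq:flatlocal}
\lambda\abs{\Lambda(g_{1},\ldots,g_{4})}\ll n_{1}n_{2}n_{3}n_{4}\biggl(\Bigl(\int p(v)q(M(x)v)\,dv\Bigr)^{1/4}+\lambda^{-1/20}\biggr)+\lambda^{-10},
\end{equation}
with $p=p[g_{1}]/n_{1}^{4}$ and $q=p[g_{2}]/n_{2}^{4}$, where $0/0$ is read as $0$.

These functions satisfy the first two conditions in \eqref{eq:hyp}. For the third, recall that $\abs{\langle\varphi_{z},\varphi_{\zeta}\rangle}=e^{-\lambda\abs{z-\zeta}^{2}/4}$. Taking the maximum over the $\sigma_{0}$-squares $Q'\subset Q_{1}$, we have
\[\abs{\langle g_{1},\varphi_{\zeta}\rangle}\ll\max_{Q'}\norm{F^{\flat}\one_{Q'}}_{2}\leq n_{1}/T.\]
By \eqref{eq:ball}, both $p$ and $\hat{p}$ have integral $O(1/T)$ over the disc of radius $\sqrt{T}$. This gives the third condition.

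We now average \eqref{eq:flatlocal} over $x$ and sum over the incident quadruples. Each $Q_{j}$ is the translate by $re_{j}$ of the $r$-square containing $z_{j}(x)$, where $e_{j}\in\mathbb{Z}^{2}$ is bounded. Fix the $e_{j}$. Then $p$ depends only on $z_{1}(x)$, $q$ depends only on $z_{2}(x)$, and $m_{j}=n_{j}^{2}/r^{2}$ is a weight evaluated at $z_{j}(x)$. The total is therefore bounded by $O(\lambda^{-1})$ plus $O(1)$ expressions of the form
\[\int_{\Omega}(J^{1/4}+\lambda^{-1/20})\,d\omega.\]
Proposition~\ref{prop:key} finishes the proof.
\end{proof}

\subsection{The Concentrated Part}\label{sec:sharp}
Here we discard all oscillation. Write $b\star b(v)=\int b(y)b(y+v)\,dy$. The following lemma takes the place of Lemma~\ref{lem:quad}.

\begin{lemma}\label{lem:linear}
Let $u_{j}\geq0$ be functions on $\R^{2}$ with $\norm{u_{j}}_{2}\leq1$, and put $p=u_{1}^{3/2}\star u_{1}^{3/2}$ and $q=u_{2}^{3/2}\star u_{2}^{3/2}$. Then $\norm{q}_{2}\leq1$, and for $x\in\Omega$,
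\[\int_{\R^{4}}\prod_{j}u_{j}(dz_{j}(x)\tau)\,d\tau\ll\biggl(\int p(v)q(M(x)v)\,dv\biggr)^{1/4}.\]
\end{lemma}
\begin{proof}
Young's inequality gives $\norm{q}_{2}\leq\norm{u_{2}^{3/2}}_{4/3}^{2}\leq1$. Omitting the arguments, we have
\[u_{1}u_{2}u_{3}u_{4}=(u_{1}^{3/2}u_{2}^{3/2}u_{4})^{1/2}(u_{1}^{2}u_{3}^{2})^{1/8}(u_{2}^{2}u_{3}^{2})^{1/8}(u_{3}^{2}u_{4}^{2})^{1/4},\]
and $\int u_{i}^{2}u_{j}^{2}\,d\tau\ll1$ for $i\neq j$. By H\"older's inequality the integral is $\ll(\int u_{1}^{3/2}u_{2}^{3/2}u_{4}\,d\tau)^{1/2}$. Now integrate first along the cosets of $\ker dz_{4}$, and remove $u_{4}$ by the Cauchy--Schwarz inequality. Two points of one coset differ by a vector $(v,Mv)$, so
\[\biggl(\int u_{1}^{3/2}u_{2}^{3/2}u_{4}\,d\tau\biggr)^{2}\ll\int p(v)q(Mv)\,dv.\qedhere\]
\end{proof}

\begin{prop}\label{prop:sharp}
For some $c>0$ we have $\Lambda(\cG^{*}F^{\sharp},f_{2},f_{3},f_{4})\ll\lambda^{-1-c}$.
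\end{prop}
\begin{proof}
We use \eqref{eq:local} with $t=\sigma$ and $F_{1}'=F^{\sharp}$, and estimate each term by \eqref{eq:hormander}. Let $u_{j}(z)$ be $\sigma^{-1}$ times the $L^{2}$ norm of $F_{j}'$ on the disc of radius $A\sigma$ about $z$, where $A$ is a large constant.

Suppose that the point $y$ makes a quadruple incident. The pairs $(x,\tau)$ with $\abs{\tau}\leq R$ and $\abs{x+\tau-y}\leq\sigma$ form a set of measure $\asymp R^{4}\sigma^{4}$, and they all have $x\in\Omega$. Since $R^{2}\asymp\sigma$, for such pairs $Q_{j}$ lies within $A\sigma$ of $z_{j}(x)+dz_{j}(x)\tau$. In particular, each pair arises from $O(1)$ quadruples. Hence
\begin{equation}\label{eq:sharp}
\lambda\abs{\Lambda(\cG^{*}F^{\sharp},f_{2},f_{3},f_{4})}\ll R^{-4}\int_{\Omega}\int_{\abs{\tau}\leq R}\prod_{j}u_{j}\bigl(z_{j}(x)+dz_{j}(x)\tau\bigr)\,d\tau\,dx+\lambda^{-9}.
\end{equation}

All the $u_{j}$ are $O(\lambda)$, so the values of $u_{1}$ below $\lambda^{-10}$ are negligible. We split the remaining values dyadically. At the cost of a factor $O(\log\lambda)$ we may replace $u_{1}$ by a function $h\one_{Y}\leq u_{1}$, with $h>0$ constant. Let $a(t)$ be the supremum of the area of $Y$ in a disc of radius $t$. The set $Y$ lies within $O(\sigma)$ of the heavy squares. This and \eqref{eq:sharpmass} give
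\begin{equation}\label{eq:areas}
a(r)\ll T^{2}\sigma^{2},\qquad h^{2}a(Tr)\ll T^{4}\sigma_{0}.
\end{equation}

From now on $u_{1}=h\one_{Y}$. Let $u_{j,z}(v)=u_{j}(z+v)\one_{\abs{v}\leq AR}$ and $n_{j}(z)^{2}=\norm{u_{j,z}}_{2}^{2}+R^{2}$. Up to a constant factor, $n_{j}^{2}/R^{2}$ is at most $1$ plus an average of translates of $\abs{F_{j}}^{2}$. Its restriction to $z_{j}(\Omega)$ is thus a bounded multiple of a weight. We apply Lemma~\ref{lem:linear} to the functions $u_{j,z}/n_{j}(z)$. This bounds the main term of \eqref{eq:sharp} by $O(\int_{\Omega}J^{1/4}\,d\omega)$, where $\norm{q_{w}}_{2}\leq1$ and
\[p_{z}=b\star b,\qquad b=(h/n_{1}(z))^{3/2}\one_{Y_{z}},\qquad Y_{z}=\{\abs{v}\leq AR:z+v\in Y\}.\]

It remains to verify \eqref{eq:hyp} for $p=p_{z}$. We have $\hat{p}\geq0$, $\norm{p}_{1}=\norm{b}_{1}^{2}$ and $\norm{\hat{p}}_{1}=\norm{b}_{2}^{2}$, so that
\[\norm{p}_{1}\norm{\hat{p}}_{1}=(h^{2}\abs{Y_{z}}/n_{1}^{2})^{3}\leq1.\]
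If $\abs{v}\abs{\eta}\leq T$, then $\abs{v}\leq Tr$ or $\abs{\eta}\leq1/r$. In the first range, \eqref{eq:areas} gives
\[\norm{\hat{p}}_{1}\int_{\abs{v}\leq Tr}p(v)\,dv\leq\norm{b}_{2}^{4}\,a(Tr)\leq\frac{h^{2}a(Tr)}{R^{2}}\ll T^{4}\lambda^{-1/10}.\]
In the second range we majorise by a Gaussian and get
\[\norm{p}_{1}\int_{\abs{\eta}\leq1/r}\hat{p}(\eta)\,d\eta\ll\frac{\norm{p}_{1}}{r^{2}}\int p(v)e^{-\abs{v}^{2}/r^{2}}\,dv\ll\norm{b}_{1}^{2}\norm{b}_{2}^{2}\,\frac{a(r)}{r^{2}}\ll T^{2}\lambda^{-1/10}.\]
Both bounds are $O(1/T)$, because $\lambda^{1/10}=T^{8}$. So Proposition~\ref{prop:key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\phi$ is not degenerate. Since $f_{1}=\cG^{*}F^{\flat}+\cG^{*}F^{\sharp}$, Propositions~\ref{prop:flat} and~\ref{prop:sharp} give \eqref{eq:main} for amplitudes supported near any given point of $U$. A finite partition of unity proves (ii).

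Conversely, suppose that the gradient of $\tilde{\phi}=\phi-\sum h_{j}(x_{j})$ vanishes on a surface $S$. Along $S$ the Hessian of $\tilde{\phi}$ annihilates the tangent plane, and by (A) it has rank at least two. Thus it is non-singular in the normal directions. Let $\chi=1$ near a point $x\in S$, and take $f_{j}=e^{-i\lambda h_{j}}\chi_{j}$, where the $\chi_{j}\geq0$ are bump functions of small support with $\chi_{j}(x_{j})>0$. Stationary phase in the two normal variables gives $\abs{\Lambda}\asymp\lambda^{-1}$ for large $\lambda$. So (ii) fails.
\end{proof}

\section{Generic Phases and Applications}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The polynomials of degree at most six in four variables form a space of dimension $210$. Let $\phi$ be analytic on an open set $U$, and suppose that $\phi+P$ is degenerate along a surface $S$ through $x\in U$. Let $y$ denote the displacement from $x$. After permuting the coordinates, $S$ is locally a graph $(y_{3},y_{4})=\kappa(y_{1},y_{2})$ with $\kappa(0)=0$. Absorbing a constant into $h_{1}$, we have
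\[(\phi+P)(x+y)=\sum_{j}h_{j}(x_{j}+y_{j})+\psi(y_{1},y_{2},y_{3}-\kappa_{1},y_{4}-\kappa_{2}),\]
where every monomial of $\psi$ has degree at least two in the last two variables.

The Taylor polynomial of order six of the right-hand side is a polynomial function of $25$ coefficients of $\sum h_{j}$, the $40$ coefficients of $\kappa$ of order at most five, and $210-28-42=140$ coefficients of $\psi$. Together with $x$ it determines $P$. So the exceptional $P$ lie in the images of finitely many smooth maps $U\times\R^{205}\to\R^{210}$, and they form a null set.

At $x^{0}$, the expressions in (A) and (B) are polynomials in the coefficients of $P$. Those in (A) are clearly not identically zero. For (B), the phase $x_{1}x_{2}+x_{2}x_{3}+x_{1}x_{3}+x_{1}^{2}x_{2}/2$ has
\[\vartheta_{4}=(1+x_{1})(dx_{1}+dx_{2})+dx_{3},\qquad\vartheta_{4}\wedge d\vartheta_{4}=dx_{1}\wedge dx_{2}\wedge dx_{3},\]
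and the other indices follow by symmetry. Hence, for almost every $P$, conditions (A) and (B) hold on a ball about $x^{0}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
Let $\mu_{j}$ be complex measures on a fixed bounded interval, with $\abs{\mu_{j}}(I)\leq B_{j}/\lambda$ for all intervals $I$ of length $1/\lambda$. Let $\psi$ be a Schwartz function with $\int\psi(y)e^{-iy\xi}\,dy=1$ for $\abs{\xi}\leq A$, where $A$ is large. Let $f_{j}$ be the convolution of $\mu_{j}$ with $\lambda\psi(\lambda\,\cdot)$. Then $\norm{f_{j}}_{\infty}\ll B_{j}$. The Fourier transform of $\chi e^{i\lambda\phi}$ decays rapidly outside a ball of radius $O(\lambda)$, so replacing the $\mu_{j}$ by the $f_{j}$ causes a negligible error. By \eqref{eq:main},
\begin{equation}\label{eq:measures}
\int\chi e^{i\lambda\phi}\,d\mu_{1}\cdots d\mu_{4}\ll\lambda^{-1-\delta}B_{1}B_{2}B_{3}B_{4}.
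\end{equation}

For (i), let $\mu_{j}$ have mass $c_{j}(n)/N$ at $n/N$. Then $B_{j}\ll1$.

For (ii), Frostman's lemma provides probability measures $\mu_{j}$ on $A_{j}$ with $B_{j}\ll\lambda^{1-s_{j}}$, where $\sum s_{j}>4-\delta$. By \eqref{eq:measures}, the image of $\chi\,d\mu_{1}\cdots d\mu_{4}$ under $\phi$ has an integrable Fourier transform. It therefore has a continuous density, which is not identically zero and is supported on $\phi(A_{1}\times\cdots\times A_{4})$.
\end{proof}

\end{document}
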